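\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}[1]{\mathbf{1}\{#1\}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\For}{\operatorname{For}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\wt}{\widetilde}

\title{Forests and planar reliability:\\ deterministic counting near Shearer's boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give deterministic algorithms that approximate the number of forests of an arbitrary graph, and the all-terminal reliability of a planar graph, within relative error $\eps$ in time $(n/\eps)^{O(\log(n/\eps))}$. Here $n$ is the number of vertices, and the degrees, edge weights and failure probabilities are unrestricted.
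The same method approximates the independence polynomial at negative weights with slack $\alpha$ in Shearer's region, in deterministic time quasi-polynomial in $n/(\alpha\eps)$ or in randomised time polynomial in $n/(\alpha\eps)$. The previous bound was exponential in $1/\sqrt{\alpha}$.
Consequently, every explicitly given extremal instance of the local lemma on which partial rejection sampling is efficient admits deterministic approximate counting in quasi-polynomial time.
\end{abstract}

\allowdisplaybreaks
\maketitle

\section{Introduction}

Several central counting problems have fully polynomial-time randomised approximation schemes (FPRASes), while no deterministic algorithm for them comes close. Two examples are all-terminal network reliability and the number of forests of a graph. They are matroid duals of each other, and both are \#\textbf{P}-hard even on planar graphs \cite{Ver05}. Guo and Jerrum \cite{GJ19} found an FPRAS for reliability. For forests, Annan \cite{Ann94} handled dense graphs, and the general case was settled twenty-five years later by Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV19}, as part of an FPRAS for all matroids. Deterministically, log-concavity gives an approximation only within a factor $2^{O(n)}$ for forests \cite{AOV18}, and the matroid FPRAS cannot be derandomised in the independence oracle model \cite{ABF94}.

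The algorithm of Guo and Jerrum uses partial rejection sampling (PRS) \cite{GJL19}, a framework that also contains cycle popping \cite{Wil96} and sink popping \cite{CPP02}. These are all \emph{extremal} instances of the Lov\'asz local lemma, meaning that bad events sharing a variable never occur together. Anand, Freifeld, Guo, Wang, and Wang \cite{AFGWW25} proposed derandomising PRS by making it local. For sink-free orientations in graphs of minimum degree at least $3$, they built a local sampler that can be stopped after $O(\log n)$ steps. Enumerating its random choices, as in \cite{FGWWY23}, gives a deterministic fully polynomial-time approximation scheme (FPTAS). They asked for an extension to all extremal instances, with reliability as the main goal.

The difficulty can be measured by the \emph{slack} $\alpha$ of an instance, which is its relative distance from the boundary of Shearer's region \cite{She85}. PRS is efficient as long as $\alpha$ is inverse polynomial, but a local exploration may then last polynomially many steps. Correlation decay \cite{Wei06} and polynomial interpolation \cite{Bar16,PR17} meet the same obstacle. The best known dependence on the slack, due to Harvey, Srivastava, and Vondr\'ak \cite{HSV18}, has $1/\sqrt{\alpha}$ in the exponent. They showed that this is optimal for their correlation decay method, and asked what the true dependence is.

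In this paper we show how to derandomise an exploration of polynomial length at quasi-polynomial cost. This handles all explicitly given extremal instances on which PRS is efficient. It also handles forests in all graphs, and hence reliability in planar graphs. It does not give an FPTAS, and reliability in general graphs remains open.

\subsection{Our contribution and technique overview}

An \emph{$\eps$-approximation} to $Z\ge0$ is a number in $[(1-\eps)Z,(1+\eps)Z]$. All numerical inputs are rational, and our running times omit a fixed polynomial in the bit length of the input. Logarithms inside $O(\cdot)$ are taken to be at least $1$. Randomised algorithms succeed with probability at least $3/4$, which can be amplified by taking medians.

For a graph $G=(V,E)$ with edge weights $w_e\ge0$, let
\[
 \For(G)=\sum_{F\subseteq E\text{ acyclic}}w(F),\qquad\text{where } w(F)=\prod_{e\in F}w_e .
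\]
This is the partition function of the arboreal gas. Unit weights give the number of forests, and constant weights give the Tutte polynomial $T_G(x,1)$ for $x>1$, up to an explicit factor.

\begin{theorem}[counting forests]\label{thm:forests}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ with nonnegative edge weights and $0<\eps<1$, computes an $\eps$-approximation to $\For(G)$ in time $(n/\eps)^{O(\log(n/\eps))}$.
\end{theorem}

If the edges of a graph fail independently, each with its own given probability, the \emph{all-terminal reliability} is the probability that the surviving graph is connected.

\begin{theorem}[planar reliability]\label{thm:rel}
There is a deterministic algorithm that, given an $n$-vertex planar graph with arbitrary failure probabilities and $0<\eps<1$, computes an $\eps$-approximation to its all-terminal reliability in time $(n/\eps)^{O(\log(n/\eps))}$.
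\end{theorem}

To our knowledge, no deterministic quasi-polynomial time approximation scheme was known for either problem.

Our next result concerns the independence polynomial. For a simple graph $G=(V,E)$, a vector $p\in\mathbb{R}_{\ge0}^V$ and $S\subseteq V$, let
\[
 q_S(p)=\sum_{J\subseteq S\text{ independent}}(-1)^{|J|}\prod_{u\in J}p_u .
\]
\emph{Shearer's region} $\Sh$ consists of all $p\ge0$ such that $q_S(p)>0$ for every $S$. We say that $p$ has \emph{slack} $\alpha$ if $(1+\alpha)p\in\Sh$. For $p\ne0$, let $\lambda^*(p)=\sup\{\lambda:\lambda p\in\Sh\}$.

\begin{theorem}[counting near Shearer's boundary]\label{thm:shearer}
Let $G$ have $n$ vertices and maximum degree $d$, and let $0<\alpha,\eps<1$ be given.
\begin{enumerate}
\item If $p$ has slack $\alpha$, an $\eps$-approximation to $q_V(p)$ can be computed in deterministic time
\[
 \left(\frac{n}{\alpha\eps}\right)^{O(\log(d/\alpha)+\log\log(n/\eps))},
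\]
and in randomised time $\poly(n,1/\alpha,1/\eps)$.
\item For any nonnegative $p\ne0$, the threshold $\lambda^*(p)$ can be computed within a factor $1+\alpha$ in deterministic time $(n/\alpha)^{O(\log(n/\alpha))}$, and in randomised time $\poly(n,1/\alpha)$.
\end{enumerate}
\end{theorem}

For comparison, the algorithm of \cite{HSV18} takes time $(n/(\alpha\eps))^{O(\log d/\sqrt\alpha)}$, and the approximate membership test for $\Sh$ derived from it takes time $(n/\alpha)^{O(\sqrt{n/\alpha}\log d)}$. Their algorithm also allows complex weights, and it is faster than our deterministic one when $d$ and $\alpha$ are both constant. Some dependence on $\alpha$ is to be expected, since the problems become \#\textbf{P}-hard when $\alpha$ is exponentially small \cite{HSV18}.

\begin{corollary}[extremal instances]\label{cor:prs}
Consider an extremal instance with $n$ bad events, on which PRS resamples at most $t$ events in expectation, where $t\ge1$. Given $t$, the dependency graph, and the probabilities of the bad events, one can deterministically compute an $\eps$-approximation to the probability that no bad event occurs in time $(nt/\eps)^{O(\log(nt)+\log\log(1/\eps))}$.
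\end{corollary}

All of these results come from one algorithm. We start from a recursion for ratios of partition functions, in which each call deletes some more vertices. The recursions that we use have nonnegative coefficients, and they consult the deleted set only to check that certain vertices are still present. Unrolling them therefore gives a positive sum over trees, in which each node must avoid the vertices deleted by its ancestors. With inverse polynomial slack, trees of some polynomial size $T$ carry almost all of the weight. For the independence polynomial this is the familiar tree recursion \cite{SS05,Wei06}. For forests, we derive such a recursion in Lemma~\ref{lem:forest-rec} and show that it has inverse polynomial slack on every graph with polynomially bounded weights. It is a vertex-deletion form of the known representation of forests by signed dimers and cycles \cite{CJSSS04,CS09,BC22}.

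We assemble the trees from pieces in $O(\log T)$ rounds, using the balanced decomposition of Valiant, Skyum, Berkowitz, and Rackoff \cite{VSBR83}. For each kind of piece we keep a weighted list of representatives. Joining two lists of length $\ell$ would normally produce $\ell^2$ pairs. The compatible pairs form a weighted bipartite graph, which is complicated but known to us. The rest of the tree is unknown, but \emph{whatever it is, it constrains the two members of a pair separately}. It therefore sees only the total weight between a set of left vertices and a set of right vertices. A cut sparsifier \cite{BSS12} preserves all these weights with $O(\ell/\xi^2)$ edges, where $\xi$ is the accuracy. So the lists grow by only a polynomial factor in each round.

It remains to control the errors, which a naive analysis would amplify by a polynomial factor in every round. We dominate each error by a ``wildcard'' piece of small weight that conflicts with nothing. The slack then absorbs all wildcards at once.

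Replacing a product by a sparse graph that preserves rectangles is the idea behind the generator of Impagliazzo, Nisan, and Wigderson \cite{INW94} and derandomised squaring \cite{RV05}. In randomised counting, balanced decompositions were used in \cite{GJKSM97}, and dynamic programming over sets of samples in \cite{ACJR21}. The closest deterministic method is the recent one of Yin and Zhang \cite{YZ26}, who also expand a vertex-deletion recursion and compress the resulting sums of products. They compress in $L^2$ with respect to an explicit Markov chain under a high-temperature condition, and then extrapolate. This gives FPTASes without degree bounds for spin systems with fixed slack. Our compression is accurate for every deleted set, which is what lets the slack tend to zero.

Section~\ref{sec:alg} describes the algorithm and Section~\ref{sec:analysis} analyses it. Section~\ref{sec:apps} derives the results above, and Section~\ref{sec:conclusion} discusses what is left open.

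\section{A dynamic programme for avoidance systems}\label{sec:alg}

We first define the recursions to which the algorithm applies.

\begin{definition}
An \emph{avoidance system} consists of a finite nonempty ground set $V$, a finite set $A$ of \emph{types}, and a finite set of \emph{rules}. A rule $r$ has a \emph{head} $h(r)\in A$, a coefficient $c_r\ge0$, a \emph{guard} $U_r\subseteq V$, and $k_r\in\{0,1,2\}$ \emph{calls} $(b_{r,i},B_{r,i})\in A\times2^V$. For a family $g=(g_a)_{a\in A}$ of nonnegative functions on $2^V$, define
\begin{equation}\label{eq:Phi}
 (\Phi g)_a(R)=\sum_{r:\,h(r)=a}c_r\,\one{U_r\cap R=\emptyset}\prod_{i=1}^{k_r}g_{b_{r,i}}(R\cup B_{r,i}).
\end{equation}
The \emph{value} of the system is the increasing limit $f=\lim_{t\to\infty}\Phi^t(0)$. The system is \emph{$\gamma$-stable} if there are functions $\varphi_a:2^V\to(0,\infty)$, together called a \emph{witness}, such that
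\begin{equation}\label{eq:stable}
 (\Phi\varphi)_a(R)+\gamma\|\varphi_a\|\le\varphi_a(R)\qquad\text{for all }a\in A,\ R\subseteq V,
\end{equation}
where $\|\varphi_a\|=\max_R\varphi_a(R)$. We write $N$ for the total number of elements, types and rules.
\end{definition}

The map $\Phi$ is monotone, so for any nonnegative family $\varphi$,
\begin{equation}\label{eq:super}
 \Phi\varphi\le\varphi\quad\Longrightarrow\quad f\le\varphi .
\end{equation}
In particular, the value of a stable system is finite, and it satisfies $f=\Phi f$ by continuity.

\begin{theorem}[evaluating stable systems]\label{thm:main}
Let $0<\gamma,\eps\le1/2$ and $T=\lceil\gamma^{-1}\lceil\log_2(2/\eps)\rceil\rceil$. Given $\gamma$, $\eps$, a $\gamma$-stable avoidance system, a type $a$ and a set $R$, one can compute $f_a(R)$ within additive error $\eps\|\varphi_a\|$ in deterministic time $(N/(\gamma\eps))^{O(\log T)}$, or in randomised time $\poly(N,1/\gamma,1/\eps)$. Here $\varphi$ is any witness, and it is not part of the input.
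\end{theorem}

\subsection{Footprints and lists}
A \emph{footprint} is a pair $[U,B]$ of subsets of $V$. It describes a piece of the recursion that needs the elements of $U$ to be present, and that deletes $B$ for the calls below it. We consider formal real linear combinations of footprints, with the bilinear product and the linear map $\pi$ given by
\[
 [U,B]\,[U',B']=\one{B\cap U'=\emptyset}\,[U\cup U',B\cup B'],\qquad \pi[U,B]=[U,\emptyset].
\]
The product is associative, with unit $I=[\emptyset,\emptyset]$. A \emph{list} is a combination $X=\sum_{i=1}^{\ell}x_i[U_i,B_i]$ with all $x_i\ge0$. Its \emph{length} is $\ell$ and its \emph{mass} is $|X|=\sum_ix_i$.

We evaluate a combination at $R,Q\subseteq V$ by
\[
 X(R,Q)=\sum_ix_i\,\one{U_i\cap R=\emptyset}\,\one{B_i\cap Q=\emptyset},\qquad X(R)=X(R,\emptyset).
\]
Think of $R$ as the set deleted above the piece, and $Q$ as the set needed below it. Note that $I(R,Q)=1$, and that $|X|=X(\emptyset,\emptyset)$ for a list. Directly from the definitions,
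\begin{equation}\label{eq:eval}
\begin{aligned}
 ([U,B]X)(R,Q)&=[U,B](R,Q)\cdot X(R\cup B,Q),\\
 (X[U,B])(R,Q)&=[U,B](R,Q)\cdot X(R,Q\cup U),\\
 (\pi X)(R,Q)&=X(R,\emptyset).
\end{aligned}
\end{equation}
Write $X\preceq Y$ if $X(R,Q)\le Y(R,Q)$ for all $R$ and $Q$, and write $\pm X\preceq Y$ if both $X\preceq Y$ and $-X\preceq Y$. By \eqref{eq:eval}, the relation $\preceq$ is preserved by $\pi$, and by multiplication with a list on either side.

The next lemma shortens products of lists. It uses the following result of Batson, Spielman, and Srivastava \cite{BSS12}. Given $0<\zeta<1$ and a graph with $k$ vertices and nonnegative edge weights, a deterministic algorithm running in time $\poly(k,1/\zeta)$ finds a subgraph with $O(k/\zeta^2)$ edges and new nonnegative weights, in which the weight of every cut is within a factor $1\pm\zeta$ of its original weight.

\begin{lemma}[sparsified product]\label{lem:product}
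Let $X,Y$ be lists of length at most $\ell$, and let $0<\xi<1$. In deterministic time $\poly(\ell,|V|,1/\xi)$ one can compute a list $X*Y$ of length $O(\ell/\xi^2)$ such that
\begin{equation}\label{eq:product}
 \pm(X*Y-XY)\preceq\xi\,|X|\,|Y|\,I .
\end{equation}
For $0<\nu<1$, a randomised algorithm running in time $\poly(\ell,|V|,1/\xi,\log(1/\nu))$ computes a list of length $O((|V|+\log(1/\nu))/\xi^2)$ that satisfies \eqref{eq:product} with probability at least $1-\nu$.
\end{lemma}

\begin{proof}
Let $X=\sum_ix_i[U_i,B_i]$ and $Y=\sum_jy_j[U'_j,B'_j]$. Form a bipartite graph on the terms of $X$ and the terms of $Y$, with edge weights $z_{ij}=x_iy_j\one{B_i\cap U'_j=\emptyset}$. Its total weight $W$ is at most $|X||Y|$. If $W=0$ we return the empty list. We have
\[
 XY=\sum_{i,j}z_{ij}[U_i\cup U'_j,B_i\cup B'_j].
\]
Fix $R$ and $Q$. Let $\mathcal I$ be the set of $i$ with $[U_i,B_i](R,Q)=1$, and let $\mathcal J$ be the set of $j$ with $[U'_j,B'_j](R,Q)=1$. The footprint attached to $ij$ evaluates to $1$ exactly when $i\in\mathcal I$ and $j\in\mathcal J$. Hence
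\[
 (XY)(R,Q)=\sum_{i\in\mathcal I,\,j\in\mathcal J}z_{ij}
 =\tfrac12\bigl(\operatorname{cut}(\mathcal I)+\operatorname{cut}(\mathcal J)-\operatorname{cut}(\mathcal I\cup\mathcal J)\bigr).
\]
The same formula holds after any reweighting of the edges. Every cut has weight at most $W$, so passing to a sparsifier with $\zeta=\xi/3$ changes each evaluation by at most $\xi W/2$.

In the randomised version, we instead draw $K$ independent edges with probabilities $z_{ij}/W$ and give each the weight $W/K$. By Hoeffding's inequality and a union bound over $(R,Q)$, all evaluations change by at most $\xi W/2$, except with probability $2\cdot4^{|V|}e^{-K\xi^2/2}$.

In both versions, suppose that $\ell'$ terms remain. We round their coefficients down to multiples of the largest integer power of two not exceeding $\xi W/(2\ell')$. This adds at most $\xi W/2$ to the error.
\end{proof}

\subsection{Derivations and contexts}
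A \emph{derivation} of type $a$ is a finite ordered tree whose root is labelled by a rule $r$ with head $a$, and whose $k_r$ subtrees are derivations of types $b_{r,1},\dots,b_{r,k_r}$. A \emph{context} of type $(a,b)$ is defined in the same way, except that exactly one subtree of type $b$, at any depth, is left out. Its place is called the \emph{hole}. We allow the empty context of type $(a,a)$, which consists of the hole alone. The \emph{size} of a derivation or context is its number of nodes, not counting the hole.

For a rule $r$ with $k$ calls and lists $L_1,\dots,L_k$, define
\begin{equation}\label{eq:rj}
\begin{aligned}
 r_0(L_1,\dots,L_k)&=c_r[U_r,\emptyset]\prod_{i=1}^k\pi([\emptyset,B_{r,i}]L_i),\\
 r_j(L_1,\dots,L_k)&=c_r[U_r,\emptyset]\Bigl(\prod_{i\ne j}\pi([\emptyset,B_{r,i}]L_i)\Bigr)[\emptyset,B_{r,j}]L_j\qquad(1\le j\le k).
\end{aligned}
\end{equation}
The empty context has $\val=I$. A tree $\tau$ with root $r$ and subtrees $\tau_1,\dots,\tau_k$ has $\val\tau=r_j(\val\tau_1,\dots,\val\tau_k)$, where $\tau_j$ contains the hole, or $j=0$ if there is no hole. Thus $\val\tau$ is a nonnegative multiple of one footprint.

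Let $\sigma\circ\tau$ be the result of placing $\tau$ in the hole of a context $\sigma$. Then
\begin{equation}\label{eq:compose}
 \val(\sigma\circ\tau)=
 \begin{cases}
 \val\sigma\cdot\val\tau&\text{if $\tau$ is a context,}\\
 \pi(\val\sigma\cdot\val\tau)&\text{if $\tau$ is a derivation.}
 \end{cases}
\end{equation}
Both cases follow by induction on the size of $\sigma$. For the second, use that lists fixed by $\pi$ commute with each other, that $\pi(X\,\pi Y)=\pi(XY)$, and that $\pi(XY)=X\,\pi Y$ whenever $\pi X=X$.

Let $X_{a,s}$ be the sum of $\val$ over derivations of type $a$ and size $s$. Let $Y_{a,b,s}$ be the sum over contexts of type $(a,b)$ and size $s$. In particular, $X_{a,0}=0$ and $Y_{a,b,0}=\one{a=b}I$. By \eqref{eq:eval},
\[
 r_0(L_1,\dots,L_k)(R)=c_r\,\one{U_r\cap R=\emptyset}\prod_iL_i(R\cup B_{r,i}).
\]
Comparing with \eqref{eq:Phi}, we see that $\Phi^t(0)_a(R)$ is the sum of $(\val\tau)(R)$ over derivations $\tau$ of type $a$ with at most $t$ levels. Therefore
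\begin{equation}\label{eq:series}
 f_a(R)=\sum_{s\ge1}X_{a,s}(R).
\end{equation}

\begin{lemma}[balanced recurrences]\label{lem:split}
For $s\ge1$,
\begin{align}
 X_{a,s}&=\sum\pi\Bigl(Y_{a,h(r),s_0}\cdot r_0\bigl(X_{b_{r,1},s_1},\dots,X_{b_{r,k_r},s_{k_r}}\bigr)\Bigr),\label{eq:X}\\
 Y_{a,b,s}&=\sum Y_{a,h(r),s_0}\cdot r_j(L_1,\dots,L_{k_r}).\label{eq:Y}
\end{align}
Both sums range over rules $r$ and integers $s_0,\dots,s_{k_r}\ge0$ with $1+s_0+\dots+s_{k_r}=s$ and $s_0<s/2$. In \eqref{eq:X} we require $s_i\le s/2$ for all $i\ge1$. In \eqref{eq:Y} we also sum over $1\le j\le k_r$, require $s_j\le s/2$, and put $L_j=Y_{b_{r,j},b,s_j}$ and $L_i=X_{b_{r,i},s_i}$ for $i\ne j$.
\end{lemma}

\begin{proof}
In a tree of size $s$, call a node \emph{heavy} if the subtree rooted at it has size greater than $s/2$. The heavy nodes form a path starting at the root. The \emph{splitting node} of a derivation is its lowest heavy node, and that of a context is the lowest heavy ancestor of its hole. Removing a node leaves a context of some size $s_0$ above it, and subtrees of sizes $s_1,\dots,s_{k_r}$ below it. The stated conditions say exactly that the removed node is the splitting node. By \eqref{eq:compose} and multilinearity, each tree contributes its value to the right-hand side exactly once.
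\end{proof}

Algorithm~\ref{alg:main} evaluates these recurrences with sparsified products. With $T$ as in Theorem~\ref{thm:main}, its parameters are
\begin{equation}\label{eq:params}
 \eta_0=\frac{\gamma}{NT},\qquad \eta=\frac{\eps\eta_0}{2},\qquad M=\frac{T+1}{\eta_0},\qquad \xi=\frac{\eta\gamma^2}{6NT^2M^2}.
\end{equation}
For $s\le T$, each recurrence has at most $2NT^2$ summands. Apart from the outer $\pi$ in \eqref{eq:X}, a summand has the form $P_0P_1P_2$. Here $P_0=c_rY_{a,h(r),s_0}[U_r,\emptyset]$, and $P_1,P_2$ are the factors coming from the calls of $r$, in the order displayed in \eqref{eq:rj}. A missing factor is taken to be $I$. Each of the other factors is obtained from a single earlier list without increasing its length.

\begin{algorithm}[ht]
\caption{Evaluating a stable avoidance system}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{an avoidance system, $\gamma$, $\eps$, a type $a^*$ and a set $R$}
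\Output{an estimate of $f_{a^*}(R)$}
set $\wt X_{a,0}=0$ and $\wt Y_{a,b,0}=\one{a=b}I$ for all $a,b\in A$\;
\For{$s=1,\dots,T$}{
 compute all $\wt X_{a,s}$ and $\wt Y_{a,b,s}$ from \eqref{eq:X} and \eqref{eq:Y}, using the stored lists $\wt X,\wt Y$ on the right and replacing each $P_0P_1P_2$ by $(P_0*P_1)*P_2$ with accuracy $\xi$\;
}
\Return $\sum_{s=1}^T\wt X_{a^*,s}(R)$\;
\end{algorithm}

\section{Analysis of the dynamic programme}\label{sec:analysis}

We now prove Theorem~\ref{thm:main}. For the randomised version, we analyse an execution in which every sparsified product satisfies \eqref{eq:product}.

By \eqref{eq:product}, $|P_0*P_1|\le2|P_0||P_1|$. Applying \eqref{eq:product} to both products and using $P_2\preceq|P_2|I$, we get
\begin{equation}\label{eq:local}
 \pm\bigl((P_0*P_1)*P_2-P_0P_1P_2\bigr)\preceq3\xi\,|P_0||P_1||P_2|\,I .
\end{equation}
The product $|P_0||P_1||P_2|$ is at most $c_r$ times the product of the masses of the stored lists in the summand. The error analysis uses only this bound and the nonnegativity of the stored lists.

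Fix a witness $\varphi$ and let $m_a=\|\varphi_a\|$. Replace $\varphi_a$ by $\varphi_a/m_a$, and $c_r$ by $c_r\prod_im_{b_{r,i}}/m_{h(r)}$. This preserves \eqref{eq:stable}, divides $X_{a,s}$ by $m_a$, and multiplies $Y_{a,b,s}$ by $m_b/m_a$. If we rescale the stored lists in the same way, the bound on the error of each summand is preserved, as it is homogeneous. So we may assume in the analysis that $\|\varphi_a\|=1$ for all $a$. Then \eqref{eq:stable} gives $\gamma\le\varphi_a\le1$, and evaluating it at $R=\emptyset$ gives
\begin{equation}\label{eq:coef}
 c_r\le\gamma^{-2}\qquad\text{for every rule }r .
\end{equation}

\begin{lemma}[truncation]\label{lem:trunc}
For all $a$ and $R$, we have $\sum_{s>T}X_{a,s}(R)\le\eps/2$.
\end{lemma}

\begin{proof}
We have $\Phi\varphi\le\varphi-\gamma\le(1-\gamma)\varphi$. Apply \eqref{eq:super} and \eqref{eq:series} to the system with coefficients $c_r/(1-\gamma)$. This gives $\sum_s(1-\gamma)^{-s}X_{a,s}(R)\le1$, so the tail is at most $(1-\gamma)^T\le\eps/2$.
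\end{proof}

To account for the sparsification errors, we enlarge the system with \emph{wildcard} rules. For each $a\in A$ and $1\le s\le T$, add one rule with head $a$ and no calls, and for each $b\in A$, one rule with head $a$ and the single call $(b,\emptyset)$. These rules have empty guards and a common coefficient $z$. A node labelled by one of them contributes $s$, rather than $1$, to the size of a tree. Let $X^z_{a,s}$ and $Y^z_{a,b,s}$ be the sums of $\val$ over derivations and contexts of size $s$ in the enlarged system.

\begin{lemma}[weight of the wildcards]\label{lem:wild}
For all $a,b\in A$ and $s\le T$,
\[
 |X^\eta_{a,s}|\le1,\qquad|Y^\eta_{a,b,s}|\le M,\qquad\text{and}\qquad\sum_{s'\ge1}|X^\eta_{a,s'}-X_{a,s'}|\le\eps/2 .
\]
\end{lemma}

\begin{proof}
With $z=\eta_0$, the wildcards add at most $\eta_0T(1+|A|)\le\gamma$ to $(\Phi\varphi)_a(R)$. Hence $\Phi\varphi\le\varphi$ still holds in the enlarged system. By \eqref{eq:super} and \eqref{eq:series} at $R=\emptyset$, its derivations of type $a$ have total mass at most $1$. Since $\eta\le\eta_0$, the first bound follows.

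Still with $z=\eta_0$, take a context of size $s\le T$ and fill its hole with the wildcard of size $1$ that has no calls. This multiplies the mass by $\eta_0$. The resulting derivation has at most $T+1$ nodes, so it arises from at most $T+1$ contexts. Thus $\eta_0|Y^{\eta_0}_{a,b,s}|\le T+1$, which gives the second bound.

Finally, $X^\eta_{a,s'}-X_{a,s'}$ is the sum over derivations containing at least one wildcard. Lowering $z$ from $\eta_0$ to $\eta$ multiplies the mass of each of them by at most $\eta/\eta_0=\eps/2$.
\end{proof}

\begin{lemma}[wildcards dominate the errors]\label{lem:dom}
Let $L$ be one of the lists $X_{a,s}$ or $Y_{a,b,s}$ with $s\le T$. Then $\pm(\wt L-L)\preceq L^\eta-L$.
\end{lemma}

\begin{proof}
Call a triple of lists $(L,\wt L,L^+)$ \emph{controlled} if $L^+-L$ is a list and $\pm(\wt L-L)\preceq L^+-L$. In that case $\wt L\preceq L^+$, and in particular $|\wt L|\le|L^+|$. Every triple $(L,L,L)$ is controlled, and controlled triples are closed under sums and under $\pi$. They are also closed under products. Indeed, $\wt X\wt Y-XY=(\wt X-X)\wt Y+X(\wt Y-Y)$. Since $\wt Y$, $X$ and $X^+-X$ are lists,
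\begin{align*}
 \pm(\wt X\wt Y-XY)&\preceq(X^+-X)\wt Y+X(Y^+-Y)\\
 &\preceq(X^+-X)Y^++X(Y^+-Y)=X^+Y^+-XY,
\end{align*}
and the last line shows that $X^+Y^+-XY$ is a list.

We prove by induction on $s$ that $(L,\wt L,L^\eta)$ is controlled. For $s=0$ the three lists coincide. Let $s\ge1$. Let $\wt\Psi$ and $\Psi^\eta$ be the right-hand side of the recurrence for $L$, evaluated with exact products on the stored lists and on the lists $X^\eta,Y^\eta$, respectively. In both cases $r$ ranges over the original rules only. By induction and the closure properties, $(L,\wt\Psi,\Psi^\eta)$ is controlled.

Each summand contains at most two lists $\wt Y$. By induction and Lemma~\ref{lem:wild}, these have mass at most $M$, and the lists $\wt X$ have mass at most $1$. By \eqref{eq:local}, \eqref{eq:coef} and \eqref{eq:params},
\[
 \pm(\wt L-\wt\Psi)\preceq2NT^2\cdot3\xi\gamma^{-2}M^2\,I=\eta I .
\]
Therefore $\pm(\wt L-L)\preceq\Psi^\eta+\eta I-L$.

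Define splitting nodes in the enlarged system as before, using its notion of size. By the proof of Lemma~\ref{lem:split}, $\Psi^\eta$ is the sum of $\val$ over those trees counted by $L^\eta$ whose splitting node is labelled by an original rule. The tree whose only node is a wildcard of size $s$ is also counted by $L^\eta$. It is not among these trees, and its value is $\eta I$. Hence $L^\eta-\Psi^\eta-\eta I$ is a list, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:wild} and~\ref{lem:dom}, the output differs from $\sum_{s\le T}X_{a,s}(R)$ by at most $\eps/2$. By Lemma~\ref{lem:trunc}, it differs from $f_a(R)$ by at most $\eps$. Undoing the normalisation gives the error $\eps\|\varphi_a\|$.

For the running time, give rank $0$ to the lists with $s=0$. For $s\ge1$, give $\wt X_{a,s}$ rank $2\lfloor\log_2s\rfloor+1$ and $\wt Y_{a,b,s}$ rank $2\lfloor\log_2s\rfloor+2$. By Lemma~\ref{lem:split}, each list depends only on lists of smaller rank. By Lemma~\ref{lem:product}, the maximum length grows by a factor $O(NT^2\xi^{-4})=\poly(N/(\gamma\eps))$ from one rank to the next. So all lengths are at most $\ell=(N/(\gamma\eps))^{O(\log T)}$. The algorithm performs $O(N^3T^3)$ sparsified products.

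In the randomised version, take $\nu$ to be a sufficiently small constant multiple of $(NT)^{-3}$. With probability at least $3/4$ all products satisfy \eqref{eq:product}. Every summand now has polynomial length, so all lengths are at most some $\ell=\poly(N/(\gamma\eps))$.

It remains to bound the bit lengths. After the rounding in Lemma~\ref{lem:product}, each coefficient is an integer of $O(\log(\ell/\xi))$ bits times a power of two. The exponent is within $O(\log(\ell/\xi))$ of the binary logarithm of a product of two nonzero input coefficients. Thus, from one rank to the next, the largest absolute exponent is multiplied by at most a constant, and increased by $O(\log(\ell/\xi))$ plus the bit length of the coefficients $c_r$. There are $O(\log T)$ ranks, so all numbers have bit length polynomial in $T$, $\log(\ell/\xi)$ and the input length.
\end{proof}

\section{Applications of the dynamic programme}\label{sec:apps}

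We begin with forests. We write $R+u$ for $R\cup\{u\}$ and $S-u$ for $S\setminus\{u\}$.

Deleting loops and edges of weight zero does not change $\For(G)$, and neither does merging parallel edges by adding their weights. So we regard $w$ as a symmetric matrix with zero diagonal, and write $w(S,S')=\sum_{x\in S,\,y\in S'}w_{xy}$. Put
\[
 D_u=1+\sum_xw_{ux},\qquad D=\max_uD_u,\qquad c^u_{xy}=w_{ux}w_{uy}+\one{x=y}\,w_{ux}.
\]

We introduce a parameter $0\le\delta\le1/(2n)$. The algorithm uses $\delta=0$, and a positive $\delta$ will provide the witness. For $S\subseteq V$ and a tree $K$ in $G[S]$, identified with its vertex set, let
\[
 \kappa_S(K)=1-\delta|K|+w(K,V\setminus S)\ \ge\ 1/2 .
\]
With $F$ ranging over the forests on the vertex set $S$, and $K$ over the components of $F$, define
\[
 Z(S)=\sum_Fw(F)\prod_K\kappa_S(K),\qquad
 Z_{u,y}(S)=\sum_{F:\ u,y\text{ in one component}}w(F)\prod_{K\not\ni u}\kappa_S(K).
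\]
We set $Z_{u,y}(S)=0$ unless $u,y\in S$. Note that $Z(S)>0$ and $Z(\emptyset)=1$, and that $Z(V)=\For(G)$ when $\delta=0$. For $R\subseteq V$ and $S=V\setminus R$, define the ratios
\[
 \rho_u(R)=\one{u\notin R}\,\frac{Z(S-u)}{Z(S)},\qquad g_{u,y}(R)=\frac{Z_{u,y}(S)}{Z(S)} .
\]

\begin{lemma}[a positive recursion for forests]\label{lem:forest-rec}
For $u\notin R$ and $y\in V$,
\begin{align}
 (D_u-\delta)\,\rho_u(R)&=1+\rho_u(R)\sum_{x\notin R+u}\ \sum_{y'\in V}c^u_{xy'}\,g_{x,y'}(R+u),\label{eq:rho}\\
 g_{u,y}(R)&=\rho_u(R)\Bigl(\one{u=y}+\sum_{x\notin R+u}w_{ux}\,g_{x,y}(R+u)\Bigr).\label{eq:g}
\end{align}
Moreover, $1/D\le\rho_u(R)\le2$ and $0\le g_{u,y}(R)\le2$.
\end{lemma}

For $\delta=0$, these are the equations of an avoidance system on $V$ with types $u$ and $(u,y)$, which we call the \emph{forest system}. Its rules are as follows, for all $u,x,y\in V$ with $x\ne u$. Thus $N=O(n^3)$.
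\[
\begin{array}{c|c|c|l}
\text{head}&\text{coefficient}&\text{guard}&\text{calls}\\\hline
u&1/D_u&\{u\}&\text{none}\\
u&c^u_{xy}/D_u&\{u,x\}&(u,\emptyset),\ ((x,y),\{u\})\\
(u,u)&1&\{u\}&(u,\emptyset)\\
(u,y)&w_{ux}&\{u,x\}&(u,\emptyset),\ ((x,y),\{u\})
\end{array}
\]

\begin{lemma}[stability of the forest system]\label{lem:forest-stable}
The forest system is $1/(40n^2D^3)$-stable, with a witness bounded by $5$. Its value is the family $(\rho,g)$ at $\delta=0$.
\end{lemma}

These two lemmas handle polynomially bounded weights. Larger weights are removed by contraction. Let $C_G(u,v)$ be the effective conductance between $u$ and $v$ when the weights are viewed as conductances. It can be computed exactly in polynomial time.

\begin{lemma}[contracting a heavy edge]\label{lem:heavy}
Let $G$ have $m$ edges, let $e=\{u,v\}$ be an edge of maximum weight, and let $0<\zeta<1$. If $w_e\ge m^3/\zeta^2$, then
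\[
 1-\zeta\ \le\ \frac{C_G(u,v)\,\For(G/e)}{\For(G)}\ \le\ 1+2\zeta .
\]
\end{lemma}

The three lemmas are proved in Section~\ref{sec:forest-proofs}. We first deduce the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:forests}]
Let $\zeta=\eps/(20n)$. While some edge has weight at least $n^6/\zeta^2$, take an edge $\{u,v\}$ of maximum weight, record $C_G(u,v)$, contract the edge, and merge parallel edges. There are fewer than $n$ such steps. Let $G'$ be the final graph. By Lemma~\ref{lem:heavy}, the product of $\For(G')$ and the recorded conductances lies between $(1-\eps/20)\For(G)$ and $e^{\eps/10}\For(G)$. So it suffices to find an $(\eps/2)$-approximation to $\For(G')$.

In $G'$ we have $D=\poly(n/\eps)$. If its vertices are $v_1,\dots,v_{n'}$, then at $\delta=0$,
\begin{equation}\label{eq:telescope}
 \For(G')=\prod_{i=1}^{n'}\frac1{\rho_{v_i}(\{v_1,\dots,v_{i-1}\})}.
\end{equation}
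Apply Theorem~\ref{thm:main} to the forest system of $G'$ with accuracy $\eps/(40nD)$. The witness is bounded by $5$ and each denominator in \eqref{eq:telescope} is at least $1/D$. Hence we obtain each denominator with relative error at most $\eps/(8n)$, which is enough. As $N$, $1/\gamma$ and $T$ are all $\poly(n/\eps)$, the running time is $(n/\eps)^{O(\log(n/\eps))}$.
\end{proof}

With the randomised version of Theorem~\ref{thm:main}, the same proof gives an FPRAS for forests that uses neither Markov chains nor log-concavity.

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Let $p_e$ be the failure probability of $e$. Delete loops and edges with $p_e=1$, and merge parallel edges by multiplying their failure probabilities. If the graph is now disconnected, the answer is $0$. Otherwise embed it in the plane. Its dual $G^*$ has $O(n)$ vertices. The minimal edge cuts of $G$ correspond to the cycles of $G^*$, so deleting a set of edges leaves $G$ connected exactly when the dual edges are acyclic. Give the dual of $e$ the weight $p_e/(1-p_e)$. The reliability then equals $\For(G^*)\prod_e(1-p_e)$, and Theorem~\ref{thm:forests} applies.
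\end{proof}

\subsection{Proofs of the lemmas on forests}\label{sec:forest-proofs}

\begin{proof}[Proof of Lemma~\ref{lem:forest-rec}]
Let $S=V\setminus R$. Fix a forest $F'$ on $S-u$ with components $K_1,\dots,K_k$. Put $a_i=w(\{u\},K_i)$ and $b_i=\kappa_S(K_i)$, so that $\kappa_{S-u}(K_i)=a_i+b_i$. Let $P=\prod_i(a_i+b_i)$ and $P_i=P/(a_i+b_i)$. After removing the factor $w(F')$, the contribution of $F'$ to $Z(S-u)$ is $P$. Its contribution to $Z_{x,y}(S-u)$ is $P_i$ if $x,y\in K_i$ for some $i$, and is zero otherwise.

A forest on $S$ that restricts to $F'$ is obtained by choosing $J\subseteq\{1,\dots,k\}$, and one edge from $u$ to each $K_i$ with $i\in J$. Let $\omega_J=\prod_{i\in J}a_i\prod_{i\notin J}b_i$. This accounts for the weights of the new edges and for the components not containing $u$. We have
\[
 \sum_J\omega_J=P,\qquad\sum_{J\ni i}\omega_J=a_iP_i .
\]
So these forests contribute $w(F')P$ to $Z_{u,u}(S)$, and $w(F')a_iP_i$ to $Z_{u,y}(S)$ when $y\in K_i$. Summing over $F'$ gives
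\begin{equation}\label{eq:Zuy}
 Z_{u,y}(S)=\one{u=y}\,Z(S-u)+\sum_xw_{ux}Z_{x,y}(S-u).
\end{equation}

The component $K$ of $u$ has $\kappa_S(K)=1-\delta+w(\{u\},R)+\sum_{i\in J}(b_i-1)$. Hence the same forests contribute to $Z(S)$ the factor $w(F')$ times
\[
 \bigl(1-\delta+w(\{u\},R)\bigr)P+\sum_i(b_i-1)a_iP_i=(D_u-\delta)P-\sum_i(a_i^2+a_i)P_i,
\]
where we used $b_iP_i=P-a_iP_i$. Since $a_i^2+a_i=\sum_{x,y\in K_i}c^u_{xy}$, summing over $F'$ gives
\begin{equation}\label{eq:ZS}
 Z(S)=(D_u-\delta)Z(S-u)-\sum_{x,y}c^u_{xy}Z_{x,y}(S-u).
\end{equation}
Dividing \eqref{eq:ZS} and \eqref{eq:Zuy} by $Z(S)$ proves \eqref{eq:rho} and \eqref{eq:g}.

As $\kappa_S\ge1/2$, we have $Z_{u,y}(S)\le2Z(S)$. Thus $g_{u,y}\le2$, and $\rho_u=g_{u,u}\le2$ by \eqref{eq:Zuy}. The bound $\rho_u(R)\ge1/D$ follows from \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forest-stable}]
Let $\rho'$ and $g'$ be the ratios at $\delta=1/(2n)$, and let $\delta$ denote this value. Put
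\[
 \theta=\frac{\delta}{2nD},\qquad\beta=\frac{\delta}{4nD^2},\qquad e_u(R)=\sum_yg'_{u,y}(R)\le2n .
\]
Then $(1+\theta)^n\le e^{\delta/(2D)}\le2$. For $u\notin R$, summing \eqref{eq:g} over $y$ gives
\begin{equation}\label{eq:e}
 e_u(R)=\rho'_u(R)\Bigl(1+\sum_{x\notin R+u}w_{ux}\,e_x(R+u)\Bigr).
\end{equation}
For $u\notin R$, define
\[
 \varphi_u(R)=(1+\theta)\rho'_u(R),\qquad
 \varphi_{u,y}(R)=(1+\theta)^{n-|R|}\bigl(g'_{u,y}(R)+\beta e_u(R)\bigr).
\]
For $u\in R$, set both to $1$. All these values lie in $(0,5]$. We claim that $\Phi\varphi\le\varphi-\beta/D$. This gives stability with $\gamma=\beta/(5D)=1/(40n^2D^3)$.

If $u\in R$, all guards fail and the claim is trivial. Let $u\notin R$. By \eqref{eq:g}, \eqref{eq:e} and $\rho'_u(R)\ge1/D$,
\[
 (\Phi\varphi)_{u,y}(R)\le(1+\theta)^{n-|R|}\Bigl(g'_{u,y}(R)+\beta\bigl(e_u(R)-\rho'_u(R)\bigr)\Bigr)\le\varphi_{u,y}(R)-\frac\beta D .
\]
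For the type $u$, note that $\sum_{x,y}c^u_{xy}=D_u(D_u-1)\le D^2$ and $2n\beta D^2=\delta/2$. By \eqref{eq:rho},
\begin{align*}
 (\Phi\varphi)_u(R)&\le\frac{(1+\theta)^n}{D_u}\Bigl((D_u-\delta)\rho'_u(R)+2n\beta D^2\rho'_u(R)\Bigr)\\
 &\le e^{\delta/(2D)}\Bigl(1-\frac{\delta}{2D}\Bigr)\rho'_u(R)\le\rho'_u(R)\le\varphi_u(R)-\frac\theta D .
\end{align*}
Since $\theta\ge\beta$, the claim holds.

The value of the system is therefore a finite solution of $f=\Phi f$. By Lemma~\ref{lem:forest-rec}, so is the unperturbed family $(\rho,g)$. We show that there is only one finite solution, by induction on $|V\setminus R|$. The entries with $u\in R$ are zero. For $u\notin R$, once the entries at $R+u$ are known, the equation for $f_u(R)$ has the form $f_u(R)=1/D_u+cf_u(R)$ with $c$ known. It has at most one finite solution, which then determines each $f_{u,y}(R)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
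Draw a forest $F$ with probability proportional to $w(F)$. Then $\For(G/e)/\For(G)=\Pr[e\in F]/w_e$. Condition on the vertex sets of the components of $F$, and let $K$ be the one containing $u$. The restriction of $F$ to $K$ is then a weighted random spanning tree of $G[K]$. By Kirchhoff's formula (see \cite[Chapter~4]{LP16}), it contains $e$ with probability $w_e/C_{G[K]}(u,v)$ if $v\in K$. Thus the ratio in the lemma is the expectation of
\[
 H=\begin{cases}C_G(u,v)/C_{G[K]}(u,v)&\text{if }v\in K,\\0&\text{otherwise.}\end{cases}
\]
We have $C_G(u,v)\le mw_e$, and $C_{G[K]}(u,v)\ge w_e$ when $v\in K$. So $0\le H\le m$.

Let $\Lambda=m^2/\zeta$, and let $\mathcal E$ be the event that no edge of weight at least $\Lambda$ joins two different components of $F$. If an edge $e'$ joins two components, adding it gives a forest whose weight is $w_{e'}w(F)$, and this map is injective. So this happens with probability at most $1/w_{e'}$. Hence $\Pr[\mathcal E]\ge1-m/\Lambda=1-\zeta/m$.

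On $\mathcal E$ we have $v\in K$, and every edge leaving $K$ has weight less than $\Lambda$. Recall that $C_G(u,v)$ is the minimum of $\sum_{\{x,y\}}w_{xy}(\psi_x-\psi_y)^2$ over potentials $\psi:V\to[0,1]$ with $\psi_u=1$ and $\psi_v=0$. Restricting a potential to $K$, or extending one from $K$ by zero, gives
\[
 C_{G[K]}(u,v)\le C_G(u,v)\le C_{G[K]}(u,v)+m\Lambda\le(1+\zeta)\,C_{G[K]}(u,v),
\]
where the last step uses $m\Lambda\le\zeta w_e$. So $1\le H\le1+\zeta$ on $\mathcal E$. It follows that the expectation of $H$ lies between $1-\zeta/m$ and $1+2\zeta$.
\end{proof}

\subsection{Independence polynomial near Shearer's boundary}

We now prove Theorem~\ref{thm:shearer} and Corollary~\ref{cor:prs}, reusing the letters $\rho$ and $g$ for the new ratios. Let $u_1,\dots,u_{d(u)}$ be the neighbours of $u$. For $0\le i\le d(u)$, let $B_{u,i}=\{u,u_1,\dots,u_i\}$, and let $\Gamma^+(u)=B_{u,d(u)}$. For $p\in\Sh$ define
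\[
 \rho_u(R)=\frac{q_{V\setminus(R+u)}}{q_{V\setminus R}},\qquad
 g_{u,i}(R)=\frac{q_{V\setminus(R\cup\Gamma^+(u))}}{q_{V\setminus(R\cup B_{u,i})}} .
\]
For $u\in S$ we have $q_S=q_{S-u}-p_uq_{S\setminus\Gamma^+(u)}$. Hence
\begin{equation}\label{eq:hc}
\begin{aligned}
 \rho_u(R)&=1+p_u\,\one{u\notin R}\,\rho_u(R)\,g_{u,0}(R),\\
 g_{u,i}(R)&=\rho_{u_{i+1}}(R\cup B_{u,i})\,g_{u,i+1}(R)\quad(i<d(u)),\qquad g_{u,d(u)}(R)=1 .
\end{aligned}
\end{equation}
These are the equations of an avoidance system with $N=O(n^2)$. They show that $\rho_u\ge1$, and that $p_ug_{u,0}(R)=1-1/\rho_u(R)<1$ for $u\notin R$. Let
\[
 t(p)=\sum_u\bigl(\rho_u(\emptyset)-1\bigr)=\sum_u\frac{p_u\,q_{V\setminus\Gamma^+(u)}}{q_V}.
\]
The following facts are known \cite{She85,SS05,HV15,HSV18}, and we include their short proofs.

\begin{lemma}\label{lem:facts}
Let $p\in\Sh$ and $\alpha>0$.
\begin{enumerate}
\item If $0\le\hat p\le p$, then $\hat p\in\Sh$, and its ratios satisfy $\hat\rho_u(\hat R)\le\rho_u(R)$ whenever $R\subseteq\hat R$.
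\item If $p$ has slack $\alpha$, then $\rho_u(R)\le1+1/\alpha$ for all $u$ and $R$.
\item If $\alpha\,t(p)<1$, then $p$ has slack $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we prove $q_{V\setminus\hat R}(\hat p)>0$ and the inequality together, by induction on $|V\setminus\hat R|$. We have $q_\emptyset=1$. If $u\notin\hat R$, then
\[
 \frac{q_{V\setminus\hat R}(\hat p)}{q_{V\setminus(\hat R+u)}(\hat p)}
 =1-\hat p_u\prod_{i<d(u)}\hat\rho_{u_{i+1}}(\hat R\cup B_{u,i})\ge1-p_ug_{u,0}(R)=\frac1{\rho_u(R)}>0 .
\]
If $u\in\hat R$, then $\hat\rho_u(\hat R)=1\le\rho_u(R)$.

For (2), let $u\notin R$, and let $g'$ denote the ratios of $(1+\alpha)p$. By (1), $p_ug_{u,0}(R)\le p_ug'_{u,0}(R)<1/(1+\alpha)$, which gives the bound.

For (3), assume $p\ne0$ and let $\lambda^*=\lambda^*(p)$. For $0\le\lambda<\lambda^*$ we have $q_S(\lambda p)\ge q_V(\lambda p)>0$ for all $S$. Some $q_S$ vanishes at $\lambda^*p$, and so $q_V(\lambda^*p)=0$. The second derivative of $\lambda\mapsto q_V(\lambda p)$ is a nonnegative combination of the $q_S(\lambda p)$, so this function is convex on $[0,\lambda^*]$. Its tangent at $\lambda=1$ gives $0\ge q_V(p)\bigl(1-(\lambda^*-1)t(p)\bigr)$. Thus $\lambda^*\ge1+1/t(p)>1+\alpha$.
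\end{proof}

\begin{lemma}[slack implies stability]\label{lem:hc-stable}
Suppose that $p$ has slack $\alpha\le1$, and let $\Delta=d+1$. The system \eqref{eq:hc} is $\alpha^2/(60\Delta^2)$-stable, with a witness such that $\|\varphi_u\|\le5/\alpha$ for all $u\in V$. Its value is $(\rho,g)$.
\end{lemma}

\begin{proof}
Let $\rho'$ and $g'$ be the ratios of $p'=(1+\alpha/3)p$. This vector has slack $\alpha/3$, so $\rho'\le4/\alpha$. Put $m_{u,i}=g'_{u,i}(\emptyset)$. By Lemma~\ref{lem:facts}(1), $g'_{u,i}(R)\le m_{u,i}$ for all $R$. Let $\theta=\alpha/(6\Delta)$ and $\beta=\theta/(2\Delta)$, so that $(1+\theta)^\Delta\le1+\alpha/3$. With $k=d(u)-i$, define
\[
 \varphi_u(R)=(1+\theta)\rho'_u(R),\qquad
 \varphi_{u,i}(R)=(1+\theta)^k\bigl(g'_{u,i}(R)+(k+1)\beta m_{u,i}\bigr).
\]
Then $\|\varphi_u\|\le5/\alpha$ and $\|\varphi_{u,i}\|\le2m_{u,i}$.

For $k\ge1$, Lemma~\ref{lem:facts}(1) gives $\rho'_{u_{i+1}}(R\cup B_{u,i})\,m_{u,i+1}\le\rho'_{u_{i+1}}(B_{u,i})\,m_{u,i+1}=m_{u,i}$. Therefore
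\[
 (\Phi\varphi)_{u,i}(R)\le(1+\theta)^k\bigl(g'_{u,i}(R)+k\beta m_{u,i}\bigr)\le\varphi_{u,i}(R)-\beta m_{u,i}.
\]
This also holds for $k=0$, where the left-hand side is $1$. For the type $u$, we use $p'_um_{u,0}<1$ to get
\[
 (\Phi\varphi)_u(R)\le1+p'_u\,\one{u\notin R}\,\rho'_u(R)\bigl(g'_{u,0}(R)+\Delta\beta m_{u,0}\bigr)
 \le\Bigl(1+\frac\theta2\Bigr)\rho'_u(R)\le\varphi_u(R)-\frac\theta2 .
\]
So \eqref{eq:stable} holds for any $\gamma\le\min\{\beta/2,\alpha\theta/10\}$, and in particular for $\gamma=\alpha^2/(60\Delta^2)$.

Finally, \eqref{eq:hc} has only one finite solution. For $u\in R$ it forces $\rho_u(R)=1$. For $u\notin R$, it expresses $g_{u,0}(R)$ through values of $\rho$ at strictly larger sets, and then gives a linear equation for $\rho_u(R)$ with nonzero constant term. By induction on $|V\setminus R|$ this determines $\rho$, and hence $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shearer}]
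For (1), write $q_V=\prod_i1/\rho_{v_i}(\{v_1,\dots,v_{i-1}\})$. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:hc-stable} with accuracy $\alpha\eps/(20n)$. As $\rho\ge1$, each ratio is obtained with relative error at most $\eps/(4n)$, which suffices. Here $T=O(\Delta^2\alpha^{-2}\log(n/(\alpha\eps)))$, and the stated running times follow.

For (2), we approach the boundary along the ray through $p$, following \cite[Section~5]{HSV18}. Any nonnegative vector $\hat p$ with $\sum_u\hat p_u<1$ lies in $\Sh$, since $1-\sum_{u\in S}\hat p_u\le q_S(\hat p)\le1$ by induction on $|S|$. Also, all entries of a vector in $\Sh$ are less than $1$. With $P=\sum_up_u$, we thus have $1/P\le\lambda^*(p)\le n/P$.

Let $\alpha'=\alpha/(8n)$ and start from $\lambda=1/(4P)$. We maintain the invariant that $\lambda p$ has slack $\alpha'$. In each step, we use Theorem~\ref{thm:main} and Lemma~\ref{lem:hc-stable} to estimate $t(\lambda p)$ within additive error $1$.
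\begin{itemize}
\item If the estimate exceeds $n/\alpha+1$, then some $\rho_u(\emptyset)$ exceeds $1+1/\alpha$. By Lemma~\ref{lem:facts}(2), $\lambda\le\lambda^*(p)\le(1+\alpha)\lambda$, and we return $\lambda$.
\item Otherwise $t(\lambda p)\le3n/\alpha$. Since $(1+\alpha')^2<1+\alpha/(3n)$, Lemma~\ref{lem:facts}(3) shows that the invariant is kept when we multiply $\lambda$ by $1+\alpha'$. We do so and repeat.
\end{itemize}
There are $O((n/\alpha)\log n)$ steps, each with $N$, $1/\gamma$ and the inverse accuracy polynomial in $n/\alpha$.

In the randomised versions of both parts, we amplify each of the polynomially many estimates and take a union bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prs}]
Let $G$ be the dependency graph and $p$ the vector of probabilities of the bad events. Adjacent events are disjoint, and the events in an independent set of $G$ are mutually independent. By inclusion--exclusion, $q_S(p)$ is the probability that no event in $S$ occurs. Since PRS terminates, these probabilities are positive, so $p\in\Sh$. On an extremal instance, the expected number of events resampled by PRS is exactly $t(p)$ \cite{KS11,GJL19}. By Lemma~\ref{lem:facts}(3), $p$ has slack $1/(2t)$, and Theorem~\ref{thm:shearer}(1) applies.
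\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The first remaining question is whether forests admit an FPTAS. The only superpolynomial cost in our algorithm is the growth of the lists in the deterministic version of Lemma~\ref{lem:product}. The randomised version shows that lists of length $O(|V|/\xi^2)$ always suffice. A deterministic polynomial-time construction of lists of length $\poly(|V|,1/\xi)$ would make all of our algorithms polynomial. This may be more than is needed, since accuracy matters only on average over the surrounding trees. Yin and Zhang \cite{YZ26} exploit such averaging when the surroundings are dominated by an explicit Markov chain, but we do not know such a chain near Shearer's boundary.

The second question is all-terminal reliability in non-planar graphs. Cluster popping \cite{GJ19} is extremal, but it has exponentially many bad events, so Corollary~\ref{cor:prs} does not give an efficient algorithm. Forests also involve exponentially many cycles. A cycle, however, can be grown one vertex at a time while remembering only its endpoints and avoiding its earlier vertices. A minimal cluster may have to return to its earlier vertices many times, and we do not know how to express this by an avoidance system of polynomial size.

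\end{document}
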